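\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\res}{res}
\def\AA{\mathbb{A}}
\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\calD{\mathcal{D}}
\def\calF{\mathcal{F}}
\def\calK{\mathcal{K}}
\def\calN{\mathcal{N}}
\def\calO{\mathcal{O}}
\def\calS{\mathcal{S}}
\def\calV{\mathcal{V}}
\def\frg{\mathfrak{g}}
\def\frgl{\mathfrak{gl}}
\def\frh{\mathfrak{h}}
\def\frm{\mathfrak{m}}
\def\frn{\mathfrak{n}}
\def\Ug{\textup{U}}
\def\sG{\mathsf{G}}
\def\one{\mathbf{1}}
\def\OI{\mathbf{O}}
\def\bH{\mathbf{H}}
\def\bM{\mathbf{M}}
\def\Lgl{\mathbf{L}^{\textup{gl}}}
\def\Lu{\mathbf{L}^{\textup{u}}}
\def\reg{\textup{reg}}

\swapnumbers
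\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem*{mthloc}{Main Theorem (Local Part)}
\newtheorem*{mthglob}{Main Theorem (Global Part)}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{question}[subsubsection]{Question}
\numberwithin{equation}{subsection}

\title[Integral Jacquet--Rallis transfer]{The Jacquet--Rallis transfer with integral coefficients and Gan--Gross--Prasad periods modulo $\ell$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Jacquet--Rallis transfer from unitary groups to general linear groups over a $p$-adic field exists with coefficients in any $\ZZ[1/2p]$-algebra, and we determine exactly the $\ZZ[1/2p]$-algebras over which it exists in the other direction. Over a CM field, we deduce $\ell$-integral forms of the Gan--Gross--Prasad criterion and of the Ichino--Ikeda formula for definite unitary groups in trivial weight, in every rank and with arbitrary ramification away from $\ell$.
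\end{abstract}

\maketitle

\section{Introduction}

\subsection{The transfer problem and its integral form}

Jacquet and Rallis \cite{JR} attack the Gan--Gross--Prasad conjecture \cite{GGP} for $\Ug_n\times\Ug_{n+1}$ by comparing two relative trace formulas. The comparison rests on two local statements. The first is the fundamental lemma. It was proved by Yun \cite{Yun} in large positive characteristic, carried to $p$-adic fields with $p$ large in Gordon's appendix to \cite{Yun}, and later proved by a local method by Beuzart-Plessis \cite{BP1}. The second is that every test function has a transfer, which is a theorem of W.~Zhang \cite{Zh}. The conjecture and its Ichino--Ikeda refinement are now theorems \cite{BPLZZ,BPCZ}. The same holds for Fourier--Jacobi periods \cite{BLX}, and a comparison for orthogonal groups has been set up in \cite{MW}.

The fundamental lemma is an identity between integers: in Yun's formulation, both sides count lattices. The transfer theorem is a statement about complex vector spaces, and it gives no bound on denominators. As these spaces have infinite dimension, it does not even show that only finitely many primes occur in the denominators. Integral transfers are known for special functions, such as those attached to maximal parahoric subgroups \cite{ZZ}. For general ramification, the comparison does not see the $\ell$-adic valuation of a period. This valuation is what matters in Iwasawa theory, as the case $n=1$ shows \cite{Va,PW}.

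\begin{question}
Over which coefficient rings does the Jacquet--Rallis transfer exist, and what does the global comparison say modulo $\ell$?
\end{question}

\subsection{Main results}\label{ss:main}

Let $F$ be a finite extension of $\QQ_p$, where $p=2$ is allowed, and let $E$ be an \'etale quadratic $F$-algebra. Write $q_F$ for the order of the residue field of $F$. Put
\[
G'=\GL_n(E)\times\GL_{n+1}(E),\qquad G_V=\Ug(V)\times\Ug(V\oplus Ee),
\]
where $V$ runs over the classes of Hermitian spaces of rank $n$ and $\langle e,e\rangle=1$.

Let $N_n(E/F)$ be the product of the distinct integers $q_{F'}+1$, where $F'/F$ runs over the extensions of degree at most $n$ for which $E\otimes_FF'$ is an unramified field extension of $F'$. Thus $N_n(E/F)=1$ if $E$ is split. If $E$ is the unramified quadratic field, then
\[
N_n(E/F)=\prod_{1\le j\le n,\ j\textup{ odd}}(q_F^j+1).
\]

\begin{mthloc}
Let $R$ be a commutative $\ZZ[1/2p]$-algebra.
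\begin{enumerate}
\item Every family $(f_V)$ of $R$-valued test functions on the groups $G_V$ matches some $R$-valued test function on $G'$.
\item Every $R$-valued test function on $G'$ matches some $R$-valued family $(f_V)$ if and only if $N_n(E/F)$ is invertible in $R$.
\end{enumerate}
\end{mthloc}

Matching is recalled in Definition \ref{def:match}. There is no banality hypothesis. For example, if $E/F$ is unramified, transfer exists in both directions over $\ZZ_\ell$ and over $\overline{\mathbb{F}}_\ell$ for every odd prime $\ell$ dividing $q_F-1$, whatever $n$ is.

Now let $E/F$ be a CM extension of number fields, with $E$ containing an imaginary quadratic field. Let $\ell$ be an odd prime, and let $\calO$ be the ring of integers of a finite extension of $\QQ_\ell$. Let $S$ be a finite set of places prime to $\ell$, at which any ramification is allowed. Put $N_S=\prod_{v\in S}N_n(E_v/F_v)$.

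The locally symmetric spaces of $G'$ contain two cycles of complementary dimensions, the Rankin--Selberg cycle and the Flicker--Rallis cycle. Translate the first by an $\calO$-valued test function $f'$ at $S$, and intersect it with the second after localizing at a non-Eisenstein ideal $\frm$. The result is a number $I_\frm(f')\in\calO$. It is a sum of contributions $I_\Pi(f')$ of cuspidal representations $\Pi$. For a positive definite space $V$, the diagonal cycle on $G_V$ gives numbers $J^V_\frm(f)\in\calO$ and $J^V_\Pi(f)$ in the same way. The precise definitions are in \S\ref{s:cycles}.

\begin{mthglob}
For every family $(f_V)$ of $\calO$-valued test functions at $S$ there is an $\calO$-valued test function $f'$ at $S$ such that
\begin{equation}\label{eq:glob}
I_\Pi(f')=\sum_VJ^V_\Pi(f_V)\textup{ for all $\Pi$ in $\frm$},\qquad\textup{hence}\qquad I_\frm(f')=\sum_VJ^V_\frm(f_V).
\end{equation}
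If $\ell\nmid N_S$, then conversely every $\calO$-valued $f'$ satisfies \eqref{eq:glob} for some $\calO$-valued family $(f_V)$.
\end{mthglob}

We draw three consequences.
\begin{itemize}
\item (Corollary \ref{c:ggp}) A Gan--Gross--Prasad criterion modulo any power of the maximal ideal of $\calO$.
\item (Corollary \ref{c:ii}) An Ichino--Ikeda formula between fractional ideals of $\calO$, in which no local factor appears.
\item (Corollary \ref{c:nonvan}) A non-vanishing theorem modulo $\ell$ for Rankin--Selberg modular symbols in every rank.
\end{itemize}

These results refine the theory in characteristic zero and depend on it. They have three limitations. The local theorem says nothing at the primes $2$ and $p$. The global theorem is proved only in trivial weight. Finally, the criterion modulo $\ell$ concerns the intersection of the two cycles, and we do not obtain a general criterion for the Rankin--Selberg cycle alone.

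\subsection{The local argument}

We keep the outline of Zhang's proof: descent, compatibility of transfer with partial Fourier transforms, and an uncertainty principle on the nilpotent cone. For the last step Zhang uses a theorem of Aizenbud \cite{Ai}. Its proof compares degrees of homogeneity, so it needs distinct powers of $q_F$ to be distinct in the coefficient field. This fails modulo $\ell$.

We regard the quotient of all test functions by the transferable ones as the target of a distribution, and we argue according to the parity of $n$. If $n$ is even, the space of traceless matrices has odd dimension. Its Weil representation is then genuine, which forces $2=0$ on the quotient. If $n$ is odd, every nilpotent matrix has a Jordan block of odd size. On the unitary side such a block kills the distribution. On the general linear side it kills the distribution up to factors $q_F^j+1$ with $j$ odd.

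The use of the Weil representation as an uncertainty principle goes back to Rallis and Schiffmann \cite{RS}; see also \cite{BP1}. The maps $\nu_c$ of \S\ref{ss:prep} and the reduction to one Jordan block come from the multiplicity one theorem of Aizenbud, Gourevitch, Rallis and Schiffmann \cite{AGRS}.

\subsection{The global approach}

A Thom form of the diagonal of the symmetric space gives a compactly supported archimedean test function. Its orbital integrals are local intersection numbers, and it matches the constant function on the compact unitary group. Its spectral terms are the numbers $I_\Pi$. The known spectral comparison then gives \eqref{eq:glob} up to a sign, and the local theorem makes the test functions integral.

The idea of transferring the constant function by means of Thom forms is due to Mihatsch and Sankaran \cite{MS}, who use Kudla--Millson forms; see \cite{MSY} for further work. A rational version of the Jacquet--Rallis trace formula was developed by Disegni and Zhang \cite{DZ}.

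\subsection{Plan of the paper}

In \S\ref{s:loc} we linearize the local problem and prove descent with coefficients. In \S\ref{s:pfloc} we prove the local part of the Main Theorem. In \S\ref{s:cycles} we define the cycles and state the global results that we quote. In \S\ref{s:pfglob} we prove the global part and its corollaries.

\subsection{Notations}

\subsubsection{}\label{n:dist} For a totally disconnected locally compact space $Z$, let $\calS(Z,R)$ be the module of locally constant compactly supported functions $Z\to R$. A \emph{distribution} is an $R$-linear map from $\calS(Z,R)$ to some $R$-module. It has a support. It factors through restriction to any closed subset containing the support.

\subsubsection{}\label{n:haar} Unless stated otherwise, a Haar measure on a $p$-adic group $H$ gives open pro-$p$ subgroups volumes in $p^{\ZZ}$. We can then integrate functions with values in any $\ZZ[1/p]$-algebra. Testing on cosets of small pro-$p$ subgroups gives the following two facts.
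\begin{enumerate}
\item[(a)] For a principal bundle $Z\to Z/H$, integration along the fibers maps $\calS(Z,R)$ onto $\calS(Z/H,R)$.
\item[(b)] A distribution $\calS(H,R)\to M$ that transforms under left translation by a continuous character $\chi:H\to\{\pm1\}$ has the form $\alpha\mapsto(\int\alpha\chi)\mu$ for a unique $\mu\in M$.
\end{enumerate}

\section{Local formulation}\label{s:loc}

In \S\ref{s:loc} and \S\ref{s:pfloc} the field $F$ is $p$-adic and $R$ is a commutative $\ZZ[1/p]$-algebra. Let $\eta$ be the quadratic character of $F^\times$ attached to $E$. Fix $\jmath\in E^\times$ with $\bar\jmath=-\jmath$.

\subsection{The setting}\label{ss:setting}

Let $e$ be the last basis vector of $E^{n+1}$ and $e^*$ the last coordinate. Let $H_1=\GL_n(E)$, embedded diagonally in $G'$, and let $H_2=\GL_n(F)\times\GL_{n+1}(F)$. We also write $\eta$ for the character $(g_n,g_{n+1})\mapsto\eta(\det g_n)^{n-1}\eta(\det g_{n+1})^n$ of $H_2$. Let $H_V=\Ug(V)$, embedded diagonally in $G_V$.

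For $\gamma=(\gamma_n,\gamma_{n+1})\in G'$ put $x=\gamma_n^{-1}\gamma_{n+1}$ and $s(\gamma)=x\bar x^{-1}$. For $\delta=(\delta_n,\delta_{n+1})\in G_V$ put $s(\delta)=\delta_n^{-1}\delta_{n+1}$, viewed in $\GL_{n+1}(E)$ through a basis of $V$. An element is \emph{regular} if $e$ and $e^*$ are cyclic for $s$. Regular elements $\gamma$ and $\delta$ \emph{match} if $s(\gamma)$ and $s(\delta)$ are conjugate under $\GL_n(E)$.

Regular orbits of $H_1\times H_2$ and of $H_V\times H_V$ are closed and have trivial stabilizers. Matching is a bijection between the regular orbits in $G'$ and those in $\coprod_VG_V$ \cite[\S2]{Zh}. For regular $\gamma$ put
\begin{equation}\label{eq:Delta}
\Delta(\gamma)=\jmath^{-n(n+1)/2}\det(x)^{-n}\det(e,se,\dots,s^ne),\qquad\omega(\gamma)=\eta(\Delta(\gamma)).
\end{equation}
We have $\Delta(\gamma)\in F^\times$ because $\bar s=s^{-1}$. The transfer factor $\omega$ differs from that of \cite{Zh} by a constant that depends only on the space $V$ matched by $\gamma$. Define
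\[
\OI_\gamma(f')=\omega(\gamma)\int_{H_1\times H_2}f'(h_1^{-1}\gamma h_2)\eta(h_2),\qquad
\OI_\delta(f)=\int_{H_V\times H_V}f(h^{-1}\delta h').
\]

\begin{defn}\label{def:match}
A function $f'\in\calS(G',R)$ and a family of functions $f_V\in\calS(G_V,R)$ \emph{match} if $\OI_\gamma(f')=\OI_\delta(f_V)$ whenever $\gamma$ matches $\delta\in G_V$.
\end{defn}

If $E$ is split, there is one space $V$, and $G'=G_V\times G_V$. Then $f'$ matches
\begin{equation}\label{eq:split}
f(g)=\int_{G_V}f'(gh,h)\,dh,
\end{equation}
and every $f$ arises in this way by \ref{n:haar}(a). This proves the local theorem in the split case.

\subsection{The linear version}

Let $\frh(V)$ be the space of self-adjoint endomorphisms of $V$. Put
\[
X_n=\frgl_n(F)\times F^n\times(F^n)^*,\qquad Y_V=\frh(V)\times V,
\]
with the natural actions of $\GL_n(F)$ and $\Ug(V)$. We write points of both spaces as $(A,v,w)$, where $w=\langle\,\cdot\,,v\rangle$ on $Y_V$.

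The \emph{invariants} of $(A,v,w)$ are the characteristic polynomial $P$ of $A$ and the linear form
\[
b:F[t]/(P)\to F,\qquad b(h)=w\,h(A)\,v.
\]
Let $B\cong F^{2n}$ be the space of all such pairs $(P,b)$. Let $B^\reg$ be the open subset where the bilinear form $b(hh')$ is nondegenerate. Over $B^\reg$ the space $X_n$ is a principal $\GL_n(F)$-bundle. Also $B^\reg$ is a disjoint union of open sets $B_V$, and the regular part of $Y_V$ is a principal $\Ug(V)$-bundle over $B_V$.

On the regular part of $X_n$ put $\omega(A,v,w)=\eta(\det(v,Av,\dots,A^{n-1}v))$. The orbital integrals
\[
\int_{\GL_n(F)}(\omega f')(gx)\,dg,\qquad\int_{\Ug(V)}f_V(gy)\,dg
\]
are functions on $B^\reg$, the second being extended by zero outside $B_V$. Let $\Lgl_n$ be the module of orbital integrals of the functions $f'\in\calS(X_n,R)$. Let $\Lu_n$ be the module spanned by those of the functions $f_V\in\calS(Y_V,R)$, for all $V$.

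\begin{lemma}\label{l:simple}
\begin{enumerate}
\item[]
\item Both modules contain $\calS(B^\reg,R)$ and are stable under multiplication by locally constant functions on $B$.
\item If $E$ is split, then $\Lgl_n=\Lu_n$.
\item Let $n=1$ and let $E$ be the unramified quadratic field. Every element of $\Lu_1$ takes values in $(q_F+1)R$ when $b(1)$ is small enough. For a compact open $U\subset F$, the orbital integral of $\one_{U\times\calO_F\times\calO_F}\in\calS(X_1,R)$ equals $\vol(\calO_F^\times)$ whenever $A\in U$ and $b(1)$ has even non-negative valuation.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion of (1) follows from \ref{n:haar}(a), and the second is clear. In (2) we have $Y_V=X_n$ and $\omega=1$. In (3), the orbital integral of $f_V$ is $\vol(\Ug(V))f_V(A,0)$ for small $v$, and $\vol(\Ug(V))\in(q_F+1)p^\ZZ$. The other integral is $\vol(\calO_F^\times)\sum_{j=0}^k(-1)^j$, where $k$ is the valuation of $b(1)$.
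\end{proof}

\subsection{Descent}\label{ss:descent}

Let $P_0=\prod_ip_i^{m_i}$ be the factorization of a monic polynomial of degree $n$ into powers of distinct irreducibles. Let $F_i=F(\alpha_i)$ be generated by a root of $p_i$, and put $E_i=E\otimes_FF_i$. On tuples of monic polynomials $P_i\in F_i[t]$ of degrees $m_i$, consider the map
\[
(P_i)\longmapsto P=\prod_i\Nm_{F_i/F}P_i.
\]
Over $\overline F$ it is multiplication of polynomials, so it is \'etale wherever the conjugates of the $P_i$ are pairwise coprime. Choose compact open neighborhoods $U_i$ of $(t-\alpha_i)^{m_i}$ so small that this holds on $\prod U_i$ and that $\prod U_i$ maps homeomorphically onto a neighborhood $U$ of $P_0$. The Chinese remainder theorem gives
\begin{equation}\label{eq:crt}
F[t]/(P)\cong\prod_iF_i[t]/(P_i).
\end{equation}
Write $b=\sum_i\Tr_{F_i/F}\circ b_i$. This identifies the pairs $(P,b)$ with $P\in U$ with the tuples $(P_i,b_i)$ with $P_i\in U_i$, and it preserves regularity.

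\begin{prop}\label{p:descent}
The module $\one_U\Lgl_n$ is spanned by the products $\prod_i\varphi_i(P_i,b_i)$ with $\varphi_i\in\one_{U_i}\Lgl_{m_i}(E_i/F_i)$. The same holds for $\Lu$.
\end{prop}

\begin{proof}
Identify $F^n$ with $\bigoplus F_i^{m_i}$. Put $M=\prod\GL_{m_i}(F_i)$, and let $X_M$ be the part of $\prod X_{m_i}(F_i)$ over $\prod U_i$. We embed $X_M$ in $X_n$, composing covectors with the traces.

If $A$ has characteristic polynomial in $U$, then \eqref{eq:crt} gives an action of $\prod F_i$ on $F^n$. This action commutes with $A$ and depends continuously on $A$. The characteristic polynomial of $A$ over $F_i$ is $P_i$, because the conjugates of the $P_i$ are coprime. Hence the part of $X_n$ over $U$ is $\GL_n(F)\times^MX_M$.

The determinant defining $\omega$ is that of the map $h\mapsto h(A)v$ from $F[t]/(P)$ to $F^n$. On $X_M$ it is the product of the norms of the corresponding determinants over the $F_i$, times the determinant of \eqref{eq:crt} in fixed bases. The character attached to $E_i$ is $\eta\circ\Nm_{F_i/F}$. Therefore $\omega=\epsilon(P)\prod\omega_i$ on $X_M$, where $\epsilon$ is a locally constant sign.

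Given $\Phi\in\calS(\GL_n(F)\times X_M,R)$, put
\[
f(gx)=\int_M\Phi(gh,h^{-1}x)\,dh,\qquad f_M(x)=\int_{\GL_n(F)}\Phi(g,x)\eta(\det g)\,dg.
\]
By \ref{n:haar}(a), every test function supported over $U$ occurs as $f$, and every test function on $X_M$ occurs as $f_M$. By Fubini's theorem their orbital integrals agree up to $\epsilon(P)$. This sign is harmless by Lemma \ref{l:simple}(1), which proves the assertion for $\Lgl$.

On $Y_V$ the algebra $\prod F_i$ acts by self-adjoint operators. So $V$ is the orthogonal sum of the trace forms of Hermitian spaces $V_i$ over $E_i/F_i$. The part of $\coprod_VY_V$ over $U$ is thus the disjoint union, over all tuples $(V_i)$, of the parts over $\prod U_i$ of
\[
\Ug(V)\times^{\prod\Ug(V_i)}\textstyle\prod_iY_{V_i}.
\]
The same argument applies, with no signs.
\end{proof}

\subsection{From the linear version to the group version}

\begin{prop}\label{p:group}
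Let $E$ be a field. Every $R$-valued family $(f_V)$ on the groups $G_V$ matches some $R$-valued $f'$ if and only if $\Lu_n\subset\Lgl_n$. Every $R$-valued $f'$ matches some $R$-valued family if and only if $\Lgl_n\subset\Lu_n$.
\end{prop}

\begin{proof}
Block decomposition gives $\frgl_{n+1}(F)=X_n\times F$ and $\frh(V\oplus Ee)=Y_V\times F$, and the groups act trivially on $F$. Two regular elements are conjugate under $\GL_n(E)$ exactly when they have the same invariants and the same last coordinate. Let the superscript $\circ$ denote the locus of elements $C$ of these spaces with $\det(C+\jmath)\ne0$.

Let $\xi=z/\bar z$ with $z\in E^\times$. Let $G'_\xi$ and $G_{V,\xi}$ be the open sets where $\det(s-\xi)\ne0$. The Cayley map
\[
C\longmapsto\xi(C+\jmath)(C-\jmath)^{-1}
\]
identifies $\frh(V\oplus Ee)^\circ$ with $H_V\backslash G_{V,\xi}$. An element $\gamma$ lies in $G'_\xi$ exactly when the imaginary part of $z^{-1}x$ is invertible. It can then be written uniquely as
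\[
\gamma=(h,\ hz(C+\jmath)g),\qquad h\in\GL_n(E),\quad C\in\frgl_{n+1}(F)^\circ,\quad g\in\GL_{n+1}(F),
\]
and $s(\gamma)$ is the Cayley transform of $C$. The polynomials $(t+\jmath)^i(t-\jmath)^{n-i}$ form a basis of the polynomials of degree at most $n$. So if $C$ has blocks $(A,v,w)$, then \eqref{eq:Delta} gives
\[
\Delta(\gamma)=c\cdot\Nm_{E/F}(\det(C+\jmath))^{-n}\det(g)^{-n}\det(v,Av,\dots,A^{n-1}v)
\]
for a constant $c\in F^\times$. Hence $\omega(\gamma)=\eta(c)\eta(\det g)^n\omega(A,v,w)$.

Integrate over $h$ and $g$ against $\eta(c)\eta(\det g)^n$, and on the unitary side integrate over $H_V$. By \ref{n:haar}(a) we obtain surjections
\[
\calS(G'_\xi,R)\to\calS(\frgl_{n+1}(F)^\circ,R),\qquad\calS(G_{V,\xi},R)\to\calS(\frh(V\oplus Ee)^\circ,R),
\]
and they preserve orbital integrals.

All these open sets are defined by conditions on characteristic polynomials. Matching is preserved by multiplication by locally constant functions of the characteristic polynomial. So if a function supported in one of the open sets has a transfer, it has one supported in the corresponding open sets. As $\xi$ varies, the sets $G'_\xi$ and $G_{V,\xi}$ cover the groups. A partition of unity now proves both ``if'' statements.

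For the converses, note that dilation by $F^\times$ preserves matching of elements and multiplies $\omega$ by a constant sign. It moves the support of any test function on $X_n\times F$ or $Y_V\times F$ into the locus $\circ$. We transfer the function there and restrict to a fixed value of the last coordinate.
\end{proof}

\section{Proof of the local main theorem}\label{s:pfloc}

By \eqref{eq:split} and Proposition \ref{p:group}, it remains to prove the following.

\begin{theorem}\label{th:lin}
Let $R$ be a $\ZZ[1/2p]$-algebra. Then $\Lu_n\subset\Lgl_n$. Equality holds if and only if $N=N_n(E/F)$ is invertible in $R$.
\end{theorem}

We prove the two inclusions by induction on $n$, for all $E/F$ at once. By Lemma \ref{l:simple}(2) we may assume that $E$ is a field. The necessity of inverting $N$ is proved in \S\ref{ss:sharp}.

\subsection{Preparations}\label{ss:prep}

Adding a scalar to $A$ preserves $\omega$ and acts on the invariants in the same way on both sides. So the trace of $A$ splits off as a factor $F$, and it suffices to treat the subspaces $\Tr A=0$. We handle the two inclusions together, using the following notation.
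\[
\begin{array}{c|c|c|c|c|c}
\textup{case}&\sG&\frg&W&\chi&R_0\\\hline
\textup{(u)}&\Ug(V)&\frh(V)^{\Tr=0}&V&1&\ZZ[1/2p]\\
\textup{(gl)}&\GL_n(F)&\mathfrak{sl}_n(F)&F^n\times(F^n)^*&\eta\circ\det&\ZZ[1/2pN]
\end{array}
\]
In case (u), a function on $\frg\times W$ is viewed as a family that is zero for the other Hermitian space. We must show that every $R$-valued test function on $\frg\times W$ has an $R$-valued transfer to the other side, for every $R_0$-algebra $R$.

By linearity it suffices to treat $R=R_0$. The subring $R_0[\mu_{8p^\infty}]$ of $\CC$ has an $R_0$-linear retraction onto $R_0$, and such a retraction commutes with orbital integrals. We therefore take
\[
R=R_0[\mu_{8p^\infty}]
\]
until the end of \S\ref{ss:odd}. This ring contains $\sqrt p$.

Fix a nontrivial additive character $\psi$ of $F$. The quadratic forms $\Tr(A^2)$ and $wv$, with self-dual measures, define partial Fourier transforms $\calF_\frg$ and $\calF_W$. They preserve $\calS(\frg\times W,R)$ and have finite order.

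\begin{theorem}[W.~Zhang {\cite[Theorem 4.17]{Zh}}]\label{th:fourier}
Let $\calF$ be either partial Fourier transform. There are eighth roots of unity $\zeta_V$ such that, whenever complex-valued functions $f'$ and $(f_V)$ on the linear spaces match, so do $\calF f'$ and $(\zeta_V\calF f_V)$.
\end{theorem}

Let $\calS^\flat\subset\calS(\frg\times W,R)$ be the submodule of functions that have an $R$-valued transfer. Consider the distribution
\[
T:\calS(\frg\times W,R)\longrightarrow M:=\calS(\frg\times W,R)/\calS^\flat,
\]
and let $\Sigma$ be its support. We must show that $M=0$. For $c\in F$ put
\[
\nu_c(A,v,w)=\Bigl(A+c\bigl(vw-\tfrac1n(wv)\cdot1\bigr),\,v,\,w\Bigr),
\]
where $vw$ is an endomorphism of rank at most one and $wv$ is a scalar.

\begin{lemma}\label{l:T}
\begin{enumerate}
\item[]
\item $T$ transforms under $\sG$ by $\chi$, and $\calS^\flat$ is stable under $\calF_\frg$ and $\calF_W$.
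\item $\Sigma$ is stable under $\sG$ and under every $\nu_c$.
\item If $(A,v,w)\in\Sigma$, then $A$ is nilpotent and $wv=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $f(g^{-1}\,\cdot\,)-\chi(g)f$ has zero orbital integrals, so it lies in $\calS^\flat$. Together with Theorem \ref{th:fourier} this gives (1).

The maps $\nu_c$ are equivariant automorphisms. They act on the invariants by the same polynomial formulas on both sides. They preserve $\omega$, because they change $(v,Av,\dots,A^{n-1}v)$ by a unipotent triangular matrix. Hence they preserve $\calS^\flat$, which gives (2).

If $n=1$, then $A=0$, and (3) follows from Lemma \ref{l:simple}(1). Let $n\ge2$. If a traceless $A$ is not nilpotent, all multiplicities $m_i$ in its characteristic polynomial are less than $n$. Moreover $N_{m_i}(E_i/F_i)$ divides $N$, since $m_i[F_i:F]\le n$. By Proposition \ref{p:descent} and induction, $\Sigma$ contains no point over $A$.

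Now let $(A,v,w)\in\Sigma$. By (2), the matrix $A+c(vw-\frac1n(wv)\cdot1)$ is nilpotent for all $c$. Hence $vw-\frac1n(wv)\cdot1$ is nilpotent. It has $-wv/n$ as an eigenvalue, so $wv=0$.
\end{proof}

\subsection{The case of even $n$}

For $a\in F$ let $\mathbf n(a)$ be multiplication by $\psi(a\Tr(A^2))$. By Lemma \ref{l:T}(3), the function $\mathbf n(a)f-f$ vanishes on $\Sigma$ for every $f$. So $\mathbf n(a)$ preserves $\calS^\flat$ and acts trivially on $M$. By Lemma \ref{l:T}(1), the same holds for $\calF_\frg\mathbf n(a)\calF_\frg^{-1}$.

These operators are the images of the upper and lower unipotent subgroups under the Weil representation of the metaplectic double cover of $\SL_2(F)$ on $\calS(\frg,\CC)$ \cite{We}. The two subgroups generate the whole cover, because they generate $\SL_2(F)$ and the cover does not split. Since $\dim_F\frg=n^2-1$ is odd, the nontrivial element of the kernel of the cover acts by $-1$.

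Thus $-1$ is a product of operators that act trivially on $M$. So $2M=0$, and $M=0$.

\subsection{The case of odd $n$}\label{ss:odd}

Suppose that $\Sigma$ is not empty. Its image in $\frg$ is a finite union of nilpotent $\sG$-orbits. Choose one of them, $\calN=\sG\cdot A$, of maximal dimension. Let $\Sigma_A\subset W$ be the fiber of $\Sigma$ over $A$, and let $\sG_A$ be the centralizer of $A$, which is unimodular.

\begin{lemma}\label{l:fiber}
\begin{enumerate}
\item[]
\item If $(v,w)\in\Sigma_A$, then $wDv=0$ for every endomorphism $D$ commuting with $A$.
\item There is a nonzero distribution $T_A:\calS(W,R)\to M$ that transforms under $\sG_A$ by $\chi$, such that $T_A$ and $T_A\circ\calF_W$ are both supported in $\Sigma_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Remove from $\frg$ the nilpotent orbits other than $\calN$ of dimension at most $\dim\calN$. This leaves an open set $\Omega$ in which $\calN$ is closed, and $\Sigma\cap(\Omega\times W)\subset\calN\times W$.

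Let $(v,w)\in\Sigma_A$. By Lemma \ref{l:T}, we have $A+c\,vw\in\calN$ for small $c$. So $vw$ is tangent to $\calN$ at $A$, that is, $vw=[C,A]$ for some endomorphism $C$. Then $wDv=\Tr(D[C,A])=0$. This proves (1).

The restriction of $T$ to $\Omega\times W$ is a nonzero distribution on $\calN\times W$. Consider the surjection
\[
r:\calS(\sG\times W,R)\to\calS(\calN\times W,R),\qquad r(\Phi)(g\cdot(A,y))=\int_{\sG_A}\Phi(gh,h^{-1}y)\,dh.
\]
By \ref{n:haar}(b) there is a distribution $T_A\ne0$ with $T(r(\alpha\otimes\varphi))=(\int\alpha\chi)\,T_A(\varphi)$. For $h\in\sG_A$, the functions $\alpha(\,\cdot\,h)\otimes\varphi(h^{-1}\,\cdot\,)$ and $\alpha\otimes\varphi$ have the same image under $r$. This gives the equivariance of $T_A$.

Suppose that $\varphi$ vanishes on $\Sigma_A$. Any extension $f\in\calS(\Omega\times W,R)$ of $r(\alpha\otimes\varphi)$ vanishes on $\Sigma$. So $f$ and $\calF_Wf$ lie in $\calS^\flat$. The restriction of $\calF_Wf$ to $\calN\times W$ is $r(\alpha\otimes\calF_W\varphi)$. Hence $T_A(\varphi)=T_A(\calF_W\varphi)=0$.
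\end{proof}

The next two lemmas contradict Lemma \ref{l:fiber}(2), and so complete the induction.

\begin{lemma}
In case \textup{(u)}, $T_A=0$.
\end{lemma}

\begin{proof}
The space $V$ is an orthogonal sum of Jordan blocks of $A$. Indeed, if $A^m=0\ne A^{m-1}$, there is a vector $y$ with $\langle A^{m-1}y,y\rangle\ne0$. It generates a nondegenerate block, and we pass to the orthogonal complement. Since $n$ is odd, we can write $V=V_1\perp V_2$, where $V_1$ is a block of odd size $m=2k+1$ and $V_2$ is stable under $A$.

Let $v\in\Sigma_A$ have component $v_1$ in $V_1$. Lemma \ref{l:fiber}(1) gives $\langle A^jv_1,v_1\rangle=0$ for all $j\ge0$. Suppose that $v_1=A^iy$, where $y$ generates $V_1$ and $i\le k$. Then
\[
\langle A^{m-1-2i}v_1,v_1\rangle=\langle A^{m-1}y,y\rangle\ne0,
\]
because $\langle A^{m-1}\,\cdot\,,\,\cdot\,\rangle$ is a nondegenerate Hermitian form on the $E$-line $V_1/AV_1$. This is impossible. Therefore
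\[
\Sigma_A\subset W_0:=A^{k+1}V_1\oplus V_2.
\]
The orthogonal complement $W_0^\perp=A^kV_1$ is not contained in $W_0$.

Since $T_A\circ\calF_W$ is supported in $W_0$, the distribution $T_A$ is invariant under translation by $W_0^\perp$. A large translation by a vector of $W_0^\perp\setminus W_0$ moves any compact set off $W_0$. As $T_A$ is supported in $W_0$, it is zero.
\end{proof}

\begin{lemma}
In case \textup{(gl)}, $T_A=0$.
\end{lemma}

\begin{proof}
Write $F^n=V_1\oplus V_2$, where $V_1$ is a Jordan block of $A$ of odd size $m$ and $V_2$ is stable under $A$. Fix a test function $\varphi_2$ on $V_2\times V_2^*$. It suffices to show that $T_1(\varphi)=T_A(\varphi\otimes\varphi_2)$ is the zero distribution on $V_1\times V_1^*$.

Put $\Lambda=F[t]/(t^m)$, and let $\res:\Lambda\to F$ be the coefficient of $t^{m-1}$. Identify $V_1$ and $V_1^*$ with $\Lambda$, so that $A$ acts by $t$ and the pairing is $(x,y)\mapsto\res(xy)$. Let $\calF$ be the Fourier transform on $V_1\times V_1^*=\Lambda^2$.

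By Lemma \ref{l:fiber}, both $T_1$ and $T_1\circ\calF$ are supported in the set where $xy=0$ in $\Lambda$. Hence $T_1$ is invariant under multiplication by $\psi(\res(axy))$ for $a\in\Lambda$, and under the conjugates of these operators by $\calF$. The scalars on $V_1$ lie in $\sG_A$, and $m$ is odd. So
\begin{equation}\label{eq:scal}
T_1(\varphi_z)=\eta(z)T_1(\varphi),\qquad\textup{where }\varphi_z(x,y)=\varphi(z^{-1}x,zy),\quad z\in F^\times.
\end{equation}

Apply the partial Fourier transform
\[
\varphi^\sharp(x,x')=\int_\Lambda\varphi(x,y)\psi(\res(yx'))\,dy,
\]
and put $T^\sharp(\varphi^\sharp)=T_1(\varphi)$. Multiplication by $\psi(\res(axy))$ becomes the substitution $(x,x')\mapsto(x,x'+ax)$, and $\calF$ becomes $(x,x')\mapsto(-x',x)$. So $T^\sharp$ is invariant under the elementary matrices, which generate $\SL_2(\Lambda)$. Also
\begin{equation}\label{eq:scal2}
(\varphi_z)^\sharp(x,x')=|z|^{-m}\varphi^\sharp(z^{-1}x,z^{-1}x').
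\end{equation}

The orbits of $\SL_2(\Lambda)$ on $\Lambda^2$ are $O_i=t^i\Lambda^2\setminus t^{i+1}\Lambda^2$ for $0\le i<m$, and $O_m=\{0\}$. Suppose that $T^\sharp\ne0$, and let $i$ be the least index such that $O_i$ lies in its support. Then $T^\sharp$ restricts to a nonzero invariant distribution on $O_i$.

By \ref{n:haar}(a) and (b), the module of $\SL_2(\Lambda)$-coinvariants of $\calS(O_i,R)$ is cyclic. Integration against the Haar measure of $t^i\Lambda^2$ maps it onto $R$, hence isomorphically. So on $O_i$ the distribution $T^\sharp$ is this Haar measure times some nonzero $\mu\in M$. Since $\dim_Ft^i\Lambda^2=2(m-i)$, the identities \eqref{eq:scal} and \eqref{eq:scal2} give
\[
\bigl(\eta(z)-|z|^{m-2i}\bigr)\mu=0\qquad\textup{for all }z\in F^\times.
\]
If $E/F$ is ramified, take a unit $z$ with $\eta(z)=-1$; then $2\mu=0$. If $E/F$ is unramified, take a uniformizer; then $(q_F^j+1)\mu=0$, where $j=|m-2i|$ is odd and at most $n$. Both factors are invertible in $R$. This contradicts $\mu\ne0$.
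\end{proof}

\subsection{The primes dividing $N$}\label{ss:sharp}

Let $R$ be a $\ZZ[1/2p]$-algebra in which $N$ is not invertible. The equality $\Lgl_n=\Lu_n$ would pass to quotients of $R$. So we may assume that $R$ is a field in which $q_{F'}+1=0$, for one of the extensions $F'$ in the definition of $N$. Then $q_{F'}-1=-2$, so $\vol(\calO_{F'}^\times)\ne0$ in $R$.

Apply Proposition \ref{p:descent} to a separable polynomial $P_0$ with $F_1=F'$ and $F_i=F$ for $i>1$. By Lemma \ref{l:simple}(3), every element of $\one_U\Lu_n$ vanishes when $b_1(1)$ is small enough. By Lemma \ref{l:simple}(1) and (3), some element of $\one_U\Lgl_n$ does not. So the two modules differ. This finishes the proof of Theorem \ref{th:lin} and of the local part of the Main Theorem. \qed

\section{Global formulation---the cycles}\label{s:cycles}

\subsection{The setting}

From now on $F$ is a totally real field of degree $d$, and $E/F$ is a CM extension containing an imaginary quadratic field. The last hypothesis is used only to quote Theorem \ref{th:gal}. We regard $G'$, $H_1$, $H_2$, $G_V$ and $H_V$ as algebraic groups over $F$. We use one $\jmath\in E^\times$ at all places, so that the transfer factors satisfy the product formula.

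Let $\ell$ be an odd prime. Let $\calO$ be the ring of integers of a finite extension of $\QQ_\ell$, with uniformizer $\varpi$, and fix an isomorphism $\overline\QQ_\ell\cong\CC$. Let $S$ be a nonempty finite set of finite places of $F$ prime to $\ell$. We assume that $S$ contains the places ramified in $E$ and the inert places above $2$.

Let $\calV$ be the set of classes of totally positive definite Hermitian spaces of rank $n$ that have a self-dual lattice at every finite $v\notin S$. By the Hasse principle, an element of $\calV$ is determined by its completions at $S$.

For finite $v\notin S$ fix compact open subgroups $K_v\subset G_V(F_v)$ and $K'_v\subset G'(F_v)$ as follows.
\begin{itemize}
\item If $v$ is inert, they are the standard hyperspecial subgroups.
\item If $v$ is split, $K_v$ is any compact open subgroup of $\GL_n(F_v)\times\GL_{n+1}(F_v)$, standard for almost all $v$, and $K'_v=K_v\times K_v$.
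\end{itemize}
In particular the level at split places above $\ell$ may be arbitrarily deep. At $v\notin S$, the Haar measure on each of our groups gives volume one to its intersection with $K_v$ or $K'_v$. At $v\in S$ we follow \ref{n:haar}.

A \emph{small level} at $S$ is a product of open pro-$p_v$ subgroups, where $p_v$ is the residue characteristic of $v$, so small that the resulting adelic level is neat. On $G'$ we also require $\eta$ to be trivial on its intersection with $H_2$. Volumes and indices of small levels are units in $\calO$.

\subsection{The cycles}

Let $Z_+=\RR_{>0}^2$ be the group of pairs of positive scalars, embedded diagonally in $G'(F_\infty)$. Let $K'_\infty$ be the standard maximal compact subgroup. Put $\calD=G'(F_\infty)/Z_+K'_\infty$, with base point $o$. The orbits $\calD_i=H_i(F_\infty)\cdot o$ are totally geodesic, of dimensions
\[
d_1=dn^2,\qquad d_2=d(n+1)^2-2,\qquad d_1+d_2=\dim\calD.
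\]
Fix orientations of $\calD$, $\calD_1$ and $\calD_2$. The groups $G'(F_\infty)$ and $H_1(F_\infty)$ are connected. A reflection in $\textup{O}(m)$ acts on real symmetric $m\times m$ matrices with determinant $(-1)^{m-1}$. So $H_2(F_\infty)$ acts on the orientation of $\calD_2$ through $\eta$.

For $K'=K'_SK'^S$ with $K'_S$ small, put
\[
X=G'(F)\backslash\calD\times G'(\AA_f)/K',\qquad X_i=H_i(F)\backslash\calD_i\times H_i(\AA_f)/(K'\cap H_i(\AA_f)).
\]
These are oriented manifolds; for $X_2$ we multiply the orientation of $\calD_2\times\{h\}$ by $\eta(h)$. The maps $X_i\to X$ are proper.

Let $\bH^j$ be the direct limit, over small levels $K'_S$, of $H^j_c(X,\calO)$ modulo torsion. It is a smooth $G'(F_S)$-module, so a function $f'\in\calS(G'(F_S),\calO)$ acts on it, by an operator that we write $\phi\mapsto f'\phi$. Define
\begin{align*}
\lambda(\phi)&=\vol(K'\cap H_1(\AA_f))\int_{X_1}\phi,&\phi&\in\bH^{d_1},\\
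\beta(\phi')&=\vol(K'\cap H_2(\AA_f))\int_{X_2}\phi',&\phi'&\in\bH^{d_2},\\
\langle\phi,\phi'\rangle&=\vol(K')\int_X\phi\cup\phi'.
\end{align*}
These numbers lie in $\calO$ and do not depend on the level. We call $\lambda$ the \emph{Rankin--Selberg cycle} and $\beta$ the \emph{Flicker--Rallis cycle}.

For $V\in\calV$, let $\bM^V$ be the module of locally constant $\calO$-valued functions on $G_V(F)\backslash G_V(\AA_f)/K^S$. It carries the pairing $\langle\phi,\phi'\rangle=\int\phi\phi'$, which is perfect at each small level, and the \emph{diagonal cycle}
\[
\mathsf p(\phi)=\int_{H_V(F)\backslash H_V(\AA_f)}\phi\ \in\calO.
\]

\subsection{The intersection numbers}

Let $\bar\rho_n$ and $\bar\rho_{n+1}$ be absolutely irreducible continuous representations of $\Gal(\overline E/E)$ over $\calO/\varpi$, of dimensions $n$ and $n+1$. They define a maximal ideal $\frm$ of the algebra of Hecke operators at almost all split places, for $G'$ and for each $G_V$. We call such an ideal \emph{non-Eisenstein}. Let $\frm^\vee$ be its image under $g\mapsto g^{-1}$.

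We say that a cuspidal representation $\Pi=\Pi_n\boxtimes\Pi_{n+1}$ of $G'(\AA)$ is \emph{in $\frm$} if it is cohomological for the trivial weight and its Hecke eigenvalues reduce to $\frm$. It is \emph{Hermitian} if $L(s,\Pi_m,\textup{As}^{(-1)^{m-1}})$ has a pole at $s=1$ for $m=n$ and $m=n+1$. We use the following known results.

\begin{theorem}\label{th:gal}
Let $\frm$ be non-Eisenstein.
\begin{enumerate}
\item \textup{(\cite{Sch}, \cite[\S4]{NT}, \cite[\S2.4]{ACC})} The map $H^*_c(X,\calO)_\frm\to H^*(X,\calO)_\frm$ is an isomorphism, and $H^*(X,\calO)_\frm\otimes_\calO\CC$ consists of cuspidal cohomology.
\item \textup{(\cite{La,Sh,KMSW,CH})} An automorphic representation of a definite unitary group that is trivial at infinity has a base change and a Galois representation, and both are compatible with it at split places prime to $\ell$. If it occurs in $\bM^V_\frm\otimes_\calO\CC$, then its base change is cuspidal, Hermitian and in $\frm$.
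\end{enumerate}
\end{theorem}

By (1) and Poincar\'e duality, the pairing between $\bH^{d_1}_\frm$ and $\bH^{d_2}_{\frm^\vee}$ is perfect at each small level. Given $f'$, choose a small level under which it is bi-invariant. Let $(\phi_i)$ and $(\phi_i^\vee)$ be dual bases of these two modules at that level. Define
\[
I_\frm(f')=\sum_i\lambda(f'\phi_i)\,\beta(\phi_i^\vee).
\]
Likewise, for a test function $f$ on $G_V(F_S)$, use dual bases of $\bM^V_\frm$ and $\bM^V_{\frm^\vee}$ to define
\[
J^V_\frm(f)=\sum_i\mathsf p(f\phi_i)\,\mathsf p(\phi_i^\vee).
\]
Both numbers lie in $\calO$ if the test functions are $\calO$-valued.

Over $\CC$, define $I_\Pi(f')$ by the same formula, with $(\phi_i)$ a basis of the $\Pi$-isotypic part. Define $J^V_\Pi(f)$ using the sum of the representations with base change $\Pi$. By Theorem \ref{th:gal},
\begin{equation}\label{eq:sum}
I_\frm=\sum_{\Pi\textup{ in }\frm}I_\Pi,\qquad J^V_\frm=\sum_{\Pi\textup{ in }\frm}J^V_\Pi,
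\end{equation}
and the sums are finite for each test function.

\subsection{The comparison in characteristic zero}

We use test functions on $G'(\AA)/Z_+$, and accordingly replace $H_2(F_\infty)$ by $H_2(F_\infty)/Z_+$ in the orbital integrals. Put $[H_1]=H_1(F)\backslash H_1(\AA)$ and $[H_2]=Z_+H_2(F)\backslash H_2(\AA)$, and define $[H_V]$ like $[H_1]$. Write $K_{\mathbf f,\pi}$ for the kernel of a test function $\mathbf f$ acting on a cuspidal subrepresentation $\pi$.

\begin{theorem}[\cite{BPLZZ,BPCZ}]\label{th:spec}
Let $\Pi$ be a Hermitian cuspidal representation of $G'(\AA)$. Let $\mathbf f'$ and $(\mathbf f_V)$ be smooth compactly supported adelic test functions that match at all places. Then
\[
\int_{[H_1]\times[H_2]}K_{\mathbf f',\Pi}(h_1,h_2)\eta(h_2)=\sum_V\sum_\pi\int_{[H_V]\times[H_V]}K_{\mathbf f_V,\pi}(h,h').
\]
Here $V$ runs over all Hermitian spaces of rank $n$, and $\pi$ over the summands with weak base change $\Pi$ in an orthogonal decomposition of the cuspidal spectrum of $G_V$.
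\end{theorem}

The global measures here are the products of the local measures that define matching, so no constant appears. If $\Pi$ is cuspidal and not Hermitian, the left side vanishes by Flicker's theorem \cite{Fl}.

\section{Proof of the global main theorem}\label{s:pfglob}

\subsection{The archimedean test function}

The exponential map identifies $\calD\times\calD$ with the tangent bundle of $\calD$. Applied to the invariant connection, the Mathai--Quillen construction \cite{MQ} gives a Thom form $\tau$ of the diagonal. It is closed, it is invariant under $G'(F_\infty)$, and we may take it supported within a bounded distance of the diagonal.

Choose positive generators $\xi_i\in\bigwedge^{d_i}T_o\calD_i$. They determine Haar measures on $H_1(F_\infty)$ and $H_2(F_\infty)/Z_+$, if the maximal compact subgroups are given volume one. Put
\[
f'_\infty(g)=\tau_{(o,go)}(\xi_1\wedge g_*\xi_2).
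\]
This is a smooth compactly supported function on $G'(F_\infty)/Z_+$. For totally positive definite $V$, give $H_V(F_\infty)$ volume one.

\begin{prop}\label{p:arch}
Up to a sign, $f'_\infty$ matches the family that is the constant function $1$ for the totally positive definite space and is zero for all other signatures.
\end{prop}

\begin{proof}
Let $\gamma\in G'(F_\infty)$ be regular. By the invariance of $\tau$,
\[
\iint f'_\infty(h_1^{-1}\gamma h_2)\eta(h_2)\,dh_1\,dh_2=\int_{\calD_1\times\gamma\calD_2}\tau.
\]
The orbit of $\gamma$ is closed and its stabilizer is trivial. So the part of $\calD_1\times\gamma\calD_2$ within a bounded distance of the diagonal is compact. Hence the right side is, up to a universal sign, the intersection number of $\calD_1$ and $\gamma\calD_2$.

These submanifolds meet exactly when the orbit of $\gamma$ meets $K'_\infty$. Suppose that $\gamma\in K'_\infty$. Since $Z_+\subset H_2(F_\infty)$, a common tangent vector at $o$ comes from the Lie algebra of $H_1\cap\gamma H_2\gamma^{-1}$, which is zero. So the intersection is transverse at $o$. It is also convex, hence it is the single point $o$. Thus $\OI_\gamma(f'_\infty)=\pm1$ if the orbit meets $K'_\infty$, and $\OI_\gamma(f'_\infty)=0$ otherwise.

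We identify these orbits one real place at a time. If $\gamma\in K'_\infty$, then $s(\gamma)$ is a unitary matrix, so $\gamma$ matches an element of the compact group $G_V$. Conversely, let $s\in\Ug(n+1)$ be regular. Choose an orthonormal eigenbasis in which $e$ has real coordinates. This shows that $s$ is $\Ug(n)$-conjugate to $ktk^{-1}$, with $k$ real orthogonal and $t$ diagonal. Then $ktk^{-1}=x\bar x^{-1}$ for the unitary matrix $x=kt^{1/2}$.

Finally, the spectral measure of $e$ identifies the regular $\Ug(n)$-orbits in $\Ug(n+1)$ with the probability measures on the circle whose support has exactly $n+1$ points. This space is connected. The orbital integral is continuous on it, so its sign is constant.
\end{proof}

\begin{prop}\label{p:coh}
Let $f'$ be a test function on $G'(F_S)$, and put $\mathbf f'=f'_\infty\otimes f'\otimes\one_{K'^S}$. For $\Pi$ in $\frm$,
\[
\int_{[H_1]\times[H_2]}K_{\mathbf f',\Pi}(h_1,h_2)\eta(h_2)=\pm I_\Pi(f'),
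\]
with a sign independent of $\Pi$ and $f'$.
\end{prop}

\begin{proof}
Choose a small level under which $f'$ is bi-invariant. The locally finite sum
\[
\calK=\sum_{\gamma\in G'(F)}(f'\otimes\one_{K'^S})(x_f^{-1}\gamma y_f)\,(1\times\gamma)^*\tau
\]
is a closed form on $X\times X$. View forms on $X$ as functions on $G'(\AA)$ with values in $\bigwedge^\bullet T_o^*\calD$. Then $\calK(x,y)(\xi_1\wedge\xi_2)$ is the usual automorphic kernel of $\mathbf f'$.

As an integral kernel, $\calK$ acts on forms by convolution with $\tau$ followed by the Hecke operator $f'$. Convolution with $\tau$ is a matrix of right convolution operators, so it preserves the forms with coefficients in $\Pi$. Since $\tau$ is a Thom form of the diagonal, it induces the identity on $H^{d_1}(X,\CC)$, up to a sign fixed by our conventions.

The representation $\Pi_\infty$ is unitary and cohomological. So the forms with coefficients in $\Pi$ are all closed, and they inject into $H^*(X,\CC)$ \cite{BW,Bo}. Therefore $\calK$ acts on those of degree $d_1$ by $\pm f'$. This means that
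\[
K_{\mathbf f',\Pi}(x,y)=\pm\sum_i(f'\phi_i)(x)(\xi_1)\cdot\phi_i^\vee(y)(\xi_2),
\]
where $(\phi_i)$ and $(\phi_i^\vee)$ are the dual bases that define $I_\Pi$, represented by cusp forms.

Cusp forms decrease rapidly, and rapidly decreasing forms compute cohomology with compact supports \cite{Bo}. With our measures this gives
\[
\int_{[H_1]}\phi(h)(\xi_1)\,dh=\lambda(\phi),\qquad\int_{[H_2]}\phi'(h)(\xi_2)\eta(h)\,dh=\beta(\phi').
\]
The proposition follows.
\end{proof}

\subsection{The proof}

Suppose that a test function $f'$ on $G'(F_S)$ matches a family indexed by all Hermitian spaces over $F_S$. Let $(f_V)_{V\in\calV}$ be the subfamily indexed by $\calV$.

We complete these to adelic functions. At infinity we use Proposition \ref{p:arch}. At a split place $v\notin S$, the function $\one_{K'_v}$ matches $\one_{K_v}$ by \eqref{eq:split}. At an inert place $v\notin S$, the fundamental lemma \cite{Yun,BP1} says that $\one_{K'_v}$ matches $\pm\one_{K_v}$ on the space with a self-dual lattice and zero on the other space. The sign comes from $\jmath$ and is $+1$ for almost all $v$.

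The resulting functions $\mathbf f_V$ vanish unless $V\in\calV$, and they act by zero on representations that are nontrivial at infinity. So Theorem \ref{th:spec} and Proposition \ref{p:coh} give
\begin{equation}\label{eq:id}
I_\Pi(f')=\epsilon\sum_{V\in\calV}J^V_\Pi(f_V)
\end{equation}
for every Hermitian $\Pi$ in $\frm$. Here $\epsilon=\pm1$ is independent of $\Pi$ and of the test functions. If $\Pi$ is not Hermitian, both sides vanish, by Flicker's theorem and Theorem \ref{th:gal}(2).

Now let $(f_V)_{V\in\calV}$ be any $\calO$-valued family. Extend it by zero to all Hermitian spaces over $F_S$, and write it as a sum of pure tensors. The ring $\calO$ is a $\ZZ[1/2p_v]$-algebra for every $v\in S$. So the local part of the Main Theorem gives an $\calO$-valued transfer $f'$. By \eqref{eq:id} and \eqref{eq:sum}, the function $\epsilon f'$ satisfies \eqref{eq:glob}. If $\ell\nmid N_S$, the second statement of the local theorem gives the converse in the same way. This proves the global part of the Main Theorem. \qed

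\subsection{Periods modulo $\ell$}

The first corollary is immediate from \eqref{eq:glob}.

\begin{cor}\label{c:ggp}
Let $\frm$ be non-Eisenstein and let $k\ge1$. Consider the following statements.
\begin{enumerate}
\item[(a)] $J^V_\frm(f)\not\equiv0\pmod{\varpi^k}$ for some $V\in\calV$ and some $\calO$-valued $f$.
\item[(b)] $I_\frm(f')\not\equiv0\pmod{\varpi^k}$ for some $\calO$-valued $f'$.
\end{enumerate}
Then \textup{(a)} implies \textup{(b)}. If $\ell\nmid N_S$, the two are equivalent.
\end{cor}

In characteristic zero, (a) expresses the non-vanishing of a unitary period. Statement (b) expresses the non-vanishing of both the Rankin--Selberg period, which computes $L(\frac12,\Pi_n\times\Pi_{n+1})$, and the Flicker--Rallis period, which detects base change.

Next we fix $\Pi$ in $\frm$. Suppose that $\sum_VJ^V_\Pi$ is nonzero and is the contribution of a single representation $\pi\subset\bM^V\otimes\CC$ of multiplicity one. By the endoscopic classification \cite{KMSW} and uniqueness in the local Gan--Gross--Prasad conjecture \cite{BP2}, the second condition follows from the first. Enlarge $\calO$ so that $\Pi$ and $\pi$ are defined over its fraction field.

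Let $\bH^{d_1}[\Pi]$, $\bH^{d_2}[\Pi^\vee]$, $\bM^V[\pi]$ and $\bM^V[\pi^\vee]$ be the integral classes in the isotypic parts. Define ideals of $\calO$ by
\begin{gather*}
\mathfrak L=\lambda(\bH^{d_1}[\Pi]),\qquad\mathfrak A=\beta(\bH^{d_2}[\Pi^\vee]),\qquad\mathfrak C(\Pi)=\langle\bH^{d_1}[\Pi],\bH^{d_2}[\Pi^\vee]\rangle,\\
\mathfrak P(\pi)=\mathsf p(\bM^V[\pi]),\qquad\mathfrak C(\pi)=\langle\bM^V[\pi],\bM^V[\pi^\vee]\rangle.
\end{gather*}
Up to local zeta integrals, the ideals in the first row are the integrally normalized central Rankin--Selberg value, Asai residues and adjoint values of $\Pi$ \cite{KMS,GHL,BR}. We do not use this interpretation.

\begin{cor}\label{c:ii}
Suppose that $\bH^{d_1}[\Pi]/\varpi$ and $\bM^V[\pi]/\varpi$ are absolutely irreducible representations of $G'(F_S)$ and $G_V(F_S)$. Then
\[
\frac{\mathfrak P(\pi)\,\mathfrak P(\pi^\vee)}{\mathfrak C(\pi)}\ \subset\ \frac{\mathfrak L\cdot\mathfrak A}{\mathfrak C(\Pi)},
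\]
and equality holds if $\ell\nmid N_S$.
\end{cor}

\begin{proof}
Take any small level deep enough that the ideals above are attained. Let $L$ be the module of invariants of $\bH^{d_1}[\Pi]$ at this level. The level has pro-order prime to $\ell$, so $L/\varpi$ is an absolutely irreducible module over its Hecke algebra. By the theorems of Burnside and Nakayama, the $\calO$-valued Hecke algebra maps onto $\End_\calO(L)$.

It follows that every stable lattice in the dual space is a multiple of the dual lattice $L^*$. In particular the invariants of $\bH^{d_2}[\Pi^\vee]$ are $\mathfrak C(\Pi)L^*$. Hence the values of $I_\Pi$ on $\calO$-valued functions form the fractional ideal
\[
\lambda(L)\beta(L^*)=\mathfrak L\,\mathfrak A\,\mathfrak C(\Pi)^{-1}.
\]
For the same reason, the values of $\sum_VJ^V_\Pi$ form $\mathfrak P(\pi)\mathfrak P(\pi^\vee)\mathfrak C(\pi)^{-1}$. Now apply \eqref{eq:glob}.
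\end{proof}

\subsection{Non-vanishing of modular symbols}

Finally we show that condition (a) of Corollary \ref{c:ggp} can be verified in every rank. Take $K^S$ standard. Let $V\in\calV$, let $\bar\rho_n$ be absolutely irreducible, and let $\frn$ be the corresponding maximal ideal for the group $\Ug(V)$. Let $r$ be the rank of the localization at $\frn$ of the module of $\calO$-valued automorphic forms on $\Ug(V)$, of some small level $U_S$ at $S$ and of hyperspecial level outside $S$.

\begin{cor}\label{c:nonvan}
Suppose that $\ell\nmid r$. Let $u\notin S$ be a split place prime to $\ell$. Suppose that $q_u\alpha\ne\alpha'$ for all eigenvalues $\alpha,\alpha'$ of $\bar\rho_n$ at a Frobenius element above $u$.

After enlarging $\calO$, there is an absolutely irreducible $\bar\rho_{n+1}$, wildly ramified at $u$, with the following property. For the resulting ideal $\frm$ and the set $S\cup\{u\}$, the number $I_\frm(f')$ is a unit for some $\calO$-valued $f'$. In particular $\lambda$ is nonzero modulo $\varpi$ on $\bH^{d_1}_\frm$, and $\beta$ is nonzero modulo $\varpi$ on $\bH^{d_2}_{\frm^\vee}$.
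\end{cor}

If one such place $u$ exists, then Chebotarev's theorem gives infinitely many, and hence infinitely many representations $\bar\rho_{n+1}$.

\begin{proof}
Let $I_m\subset\GL_m(F_u)$ be the standard pro-$p_u$ Iwahori subgroup. Let $\theta$ be an affine generic character of $I_{n+1}$ \cite{GR,KL}. Its restriction to $I_n=I_{n+1}\cap\GL_n(F_u)$ is inflated from a nondegenerate character of the upper unipotent group over the residue field.

Choose an $\calO$-valued test function $f_{n+1}$ on $\Ug(V\oplus Ee)(\AA_f)$ as follows. Outside $S\cup\{u\}$ it is the unit. At $u$ it is $\theta\one_{I_{n+1}}$. At $S$ it is an extension of the function $\vol(U_S)^{-1}\one_{U_S}$ on $\Ug(V)(F_S)$. Let $g$ be the restriction of $f_{n+1}$ to $\Ug(V)(\AA_f)$.

Suppose that $\gamma$ is rational and that $f_{n+1}(h^{-1}\gamma h')\ne0$ for some $h,h'\in\Ug(V)(\AA_f)$. Then $\langle\gamma e,e\rangle$ lies in a fixed compact subset of the finite ad\`eles of $E$, and it has absolute value at most one at infinity. So it lies in a finite set. Cut off $f_{n+1}$ at $S$ to the locus where $\langle\gamma e,e\rangle$ is very close to $1$. This does not change $g$, and it forces $\langle\gamma e,e\rangle=1$. By definiteness we then have $\gamma e=e$. Therefore the automorphic kernels satisfy
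\begin{equation}\label{eq:ker}
K_{f_{n+1}}(h,h')=K_g(h,h'),\qquad h,h'\in\Ug(V)(\AA_f).
\end{equation}

Let $\pi'$ be an automorphic representation of $\Ug(V\oplus Ee)$, trivial at infinity, on which $f_{n+1}$ acts nontrivially. Then $\pi'_u$ is a simple supercuspidal representation \cite{GR,KL}. So, at a place above $u$, the Galois representation of $\pi'$ has Swan conductor one and has no invariants under wild inertia. Both properties pass to the reduction modulo $\varpi$, since $p_u\ne\ell$. Each constituent of the reduction has a positive integer as its Swan conductor, so the reduction is absolutely irreducible. Only finitely many such reductions $\bar\rho_{n+1}$ occur, and we enlarge $\calO$ so that they are defined over $\calO/\varpi$.

Let $f_n$ be the idempotent of a small level at $S\cup\{u\}$ under which $g$ is bi-invariant, and put $f=f_n\otimes f_{n+1}$. Summing over these $\bar\rho_{n+1}$ and using \eqref{eq:ker}, we get
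\[
\sum_{\bar\rho_{n+1}}J^V_\frm(f)=\iint K_{f_n,\frn}(h,h')K_g(h,h')\,dh\,dh'.
\]
The right side is the trace of the function $h\mapsto g(h^{-1})$ on the automorphic forms on $\Ug(V)$ localized at $\frn$.

By the hypothesis on $u$, every lift of $\bar\rho_n$ is unramified above $u$. So every representation contributing to this trace is an irreducible unramified principal series at $u$. Such a representation contains the character $\theta|_{I_n}$ exactly once, by the uniqueness of Whittaker vectors over the residue field. The trace is therefore $\vol(I_n)\,r$, which is a unit.

Hence $J^V_\frm(f)$ is a unit for some $\bar\rho_{n+1}$. Corollary \ref{c:ggp} with $k=1$ finishes the proof.
\end{proof}

\end{document}
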